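\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}

\title{The Computational Threshold for Counting Colorings\\ of Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the computational threshold for approximately counting the proper $q$-colorings of planar graphs of large maximum degree $\Delta$. It lies at $q=(1+o(1))\Delta/(2\ln\Delta)$. Above this value we give a deterministic FPTAS. Below it there is no FPRAS unless $\mathrm{NP}=\mathrm{RP}$. Thus the problem stays tractable far beyond the range of strong spatial mixing, which requires $q>\Delta$.

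The algorithm eliminates the graph in blocks of constant size and keeps a truncated expansion of the interaction that the eliminated part induces on the rest. The same expansion shows that, in every proper minor-closed class, all complex roots of the chromatic polynomial have modulus at most $(1+o(1))\Delta/\ln\Delta$. This bound is attained by $K_{2,\Delta}$. For $q$ above it we obtain an FPTAS on every such class.
\end{abstract}

\section{Introduction}

The number of proper $q$-colorings of a graph $G=(V,E)$ is the partition function
\[
P(G,q)=\sum_{c\in[q]^V}\prod_{uv\in E}\bigl(1-\delta_{uv}(c)\bigr),
\]
where $\delta_{uv}(c)$ indicates that $u$ and $v$ have the same color. It is the standard example of a spin system with more than two states.

For antiferromagnetic two-state systems on graphs of bounded degree, approximate counting becomes hard at the point where correlation decay fails~\cite{Weitz,Sly,SlySun}. Yin and Zhang~\cite{YZ} asked how the two notions are related for other counting problems. They proved one direction for planar graphs: strong spatial mixing gives a deterministic fully polynomial-time approximation scheme (FPTAS) for a large class of Holant problems, colorings among them. This leaves open where tractability actually ends. For colorings the question is:

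\begin{quote}
For which $q$ and $\Delta$ can $P(G,q)$ be approximated in polynomial time on planar graphs of maximum degree $\Delta$?
\end{quote}

\paragraph{Algorithms.}
With the mixing result of~\cite{GMP}, the algorithm of~\cite{YZ} applies to triangle-free planar graphs with about $1.763\Delta$ colors or more. No argument based on strong spatial mixing can reach $q\le\Delta$, since a coloring of the leaves of a $\Delta$-regular tree can then force the color of the root. All deterministic algorithms known to us need $q>\Delta$. Randomized algorithms do better: Hayes, Vera and Vigoda~\cite{HVV} proved that Glauber dynamics mixes in polynomial time on planar graphs when $q\ge C\Delta/\log\Delta$, for a sufficiently large constant $C$.

\paragraph{Hardness.}
Guo and Zhang~\cite{GZ} recently proved that, for every $q\ge4$, approximating $P(G,q)$ is NP-hard on planar graphs with no bound on the degree. This confirmed a conjecture of Welsh. The degree at which hardness begins was not determined.

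\subsection{Our results}

We answer the question asymptotically, including the leading constant. Fix $\eps>0$ and let $\Delta$ be large.
\begin{itemize}
\item If $q\ge(1+\eps)\Delta/(2\ln\Delta)$, there is an FPTAS on planar graphs of maximum degree $\Delta$. The exponent of its running time depends only on $\eps$.
\item If $3\le q\le(1-\eps)\Delta/(2\ln\Delta)$, there is no FPRAS on these graphs unless $\mathrm{NP}=\mathrm{RP}$.
\item In every proper minor-closed class, $P(G,q)\ne0$ for all complex $q$ with $|q|\ge(1+\eps)\Delta/\ln\Delta$, and there is an FPTAS for integers $q$ in this range. The bound on the roots is best possible, already for planar graphs.
\end{itemize}

The constant has a simple explanation. Two vertices with $\ell$ common neighbors of degree two prefer to share a color, by a factor of about $e^{\ell/q}$. A lattice built from such bundles gains $e^{\Delta/(2q)}$ per vertex by being monochromatic, and loses a factor $q$. So it orders at $\Delta=2q\ln q$, and an ordered region can stand in for a vertex of arbitrarily high degree. Our main task is to prove that nothing in a planar graph causes hardness earlier.

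Our algorithms need $q$ to be large, and we do not determine the threshold degree for any particular $q$. For a general proper minor-closed class containing the planar graphs, our bounds differ by a factor of two.

\paragraph{Technical contributions.}
In our range $\Delta/q$ is of order $\ln q$, so the usual convergence criteria for the cluster expansion fail. Moreover, once $\Delta>q\ln q$, small sets of vertices can be locked to a common color, and such a set can in turn act as a common neighbor that locks other vertices together. We therefore do not expand around a fixed reference measure. We eliminate the graph in blocks of constant size and split the induced interaction into two parts. The first is a pair interaction supported on a planar minor of $G$, and we treat it exactly. The second is a remainder, which we expand. The remainder can be large at some vertices, but we show that it is always small on average. A separator argument then finds a block on which the remainder is small and which its neighbors are unlikely to lock.

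\subsection{Related work}

Sokal~\cite{Sokal} proved that the chromatic roots of every graph have modulus $O(\Delta)$. Brown, Hickman, Sokal and Wagner~\cite{BHSW} obtained the bound $(1+o(1))\Delta/\ln\Delta$ for generalized theta graphs and showed that $K_{2,\Delta}$ attains it. We know of no earlier sublinear bound for all planar graphs. On general graphs, an FPTAS is known for $q\ge1.809\Delta$ and large $\Delta$~\cite{CFGZZ}, and the problem is NP-hard for even $q$ with $4\le q<\Delta$~\cite{GSV}.

Truncating a convergent expansion to count approximately is the method of~\cite{Barvinok,PR,HPR}. Our algorithm is a form of bucket elimination~\cite{Dechter}. Choosing a light pivot by averaging and then simplifying the fill-in is familiar from approximate Gaussian elimination~\cite{KS}. The hardness proof follows Sly's use of phase gadgets~\cite{Sly}. Goldberg, Jerrum and McQuillan~\cite{GJM} used lattice gadgets of this kind for planar two-state systems.

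\section{Models and statement of results}

\subsection{Colorings}
Graphs are simple, $n=|V|$, and $\Delta$ is an upper bound on the degrees. For a set $A$ of vertices, $\delta_A$ indicates that all of them have the same color. The function $P(G,q)$ is a polynomial in $q$, so it is defined for complex $q$. An FPTAS approximates it within a factor $e^{\pm\xi}$ in time polynomial in $n$ and $1/\xi$. An FPRAS does so with probability at least $3/4$.

\subsection{Planarity and minors}
A planar graph on $N$ vertices has at most $3N$ edges, and at most $2N$ if it is bipartite. We also use two standard theorems.

\begin{theorem}[Lipton and Tarjan~\cite{LT}]\label{thm:LT}
For every $\alpha>0$ there is an integer $b(\alpha)$ such that every planar graph on $N$ vertices has a set of at most $\alpha N$ vertices whose removal leaves components with at most $b(\alpha)$ vertices each.
\end{theorem}

\begin{theorem}[Mader~\cite{Mader}]\label{thm:Mader}
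For every proper minor-closed class $\cG$ there is an integer $c_\cG\ge1$ such that each $N$-vertex graph in $\cG$ has at most $c_\cG N$ edges.
\end{theorem}

\subsection{The random-cluster model}
The free random-cluster measure on a square box in $\mathbb Z^2$ gives a set $F$ of open edges probability proportional to $(p/(1-p))^{|F|}q^{k(F)}$, where $k(F)$ counts clusters. We use its standard properties for $q\ge1$: the domain Markov property, monotonicity in the boundary condition, the FKG inequality, duality, and the coupling with the Potts model~\cite{Grimmett}. A dual edge is open when the edge it crosses is closed. Dual vertices lying outside the box are kept distinct.

\begin{theorem}[\cite{BDC,Alexander}]\label{thm:decay}
Let $q\ge1$ and $p>\sqrt q/(1+\sqrt q)$. There are $C_0,c_0>0$ such that, under the free measure on any square box, any two dual vertices $x,y$ are joined by an open dual path with probability at most $C_0e^{-c_0\|x-y\|_\infty}$.
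\end{theorem}

The dual model is subcritical, so its connectivities decay exponentially by~\cite{BDC}. The passage to finite boxes with wired boundary is due to~\cite{Alexander}; see also~\cite{BS}.

\subsection{Main results}

\begin{theorem}\label{thm:alg}
For every $\eps>0$ there is $q_0$ such that one deterministic algorithm approximates $P(G,q)$ within $e^{\pm\xi}$, in time $(nq/\xi)^{O_\eps(1)}$, for all integers $q\ge q_0$ and all planar graphs $G$ with $\Delta\le(2-\eps)q\ln q$. In the same time one can sample a proper coloring within total variation distance $\xi$ of uniform.
\end{theorem}

\begin{theorem}\label{thm:hard}
Let $q\ge4$, and let $\ell$ be the least integer with $\bigl(\frac{q-1}{q-2}\bigr)^\ell>1+\sqrt q$. Unless $\mathrm{NP}=\mathrm{RP}$, there is no FPRAS for $P(G,q)$ on triangle-free planar graphs of maximum degree $4\ell$. Here $4\ell\le2q\ln q+4\sqrt q+4$.
\end{theorem}

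\begin{theorem}\label{thm:minor}
For every proper minor-closed class $\cG$ and every $\eps>0$ there is $q_0$ with the following property. If $G\in\cG$, $q\in\mathbb C$, $|q|\ge q_0$ and $\Delta\le(1-\eps)|q|\ln|q|$, then $P(G,q)\ne0$. For positive integers $q$ in this range, $P(G,q)$ can be approximated deterministically within $e^{\pm\xi}$ in time $(nq/\xi)^{O_{\cG,\eps}(1)}$.
\end{theorem}

\section{Structure of the effective interaction}\label{sec:structure}

This section defines the elimination process. Until the end of Section~\ref{sec:fptas}, $G$ is planar and, after rescaling $\eps$,
\[
0<\eps<\tfrac14,\qquad \Delta\le(2-4\eps)\,q\ln q .
\]
Put $d=\lceil60/\eps\rceil$ and $b=b(\eps/3)$. Let $\beta$ be the number of partitions of a $b$-element set, and put $\lambda=16\beta$. Finally let
\[
s=1-\frac{\eps}{100},\qquad \theta=q^{-s},\qquad \kappa=q^{-\eps/8},\qquad L=2q^{1-s}\ln q .
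\]
We assume that $q$ is large in terms of $\eps$. Then
\begin{equation}\label{eq:scales}
\Delta\theta\le L,\qquad \theta\ln q\le\kappa^2,\qquad \kappa L\ln q=o(1).
\end{equation}
Constants in $O(\cdot)$ depend only on $\eps$. In particular they do not depend on the number of elimination steps.

\subsection{Terms and states}

\begin{definition}[term]
A \emph{term} $t$ on $U\subseteq V$ consists of a coefficient $a_t$, a finite set of \emph{legs}, and a partition of the legs into \emph{classes}. Each leg sits at a vertex of $U$, and several legs may sit at one vertex. The term represents the function that equals $a_t$ if the vertices of each class have a common color, and $0$ otherwise. We write $|t|$ for its number of legs and $|t|_A$ for the number sitting in $A$. Its \emph{weight} is
\[
\|t\|=|a_t|^s\lambda^{|t|}.
\]
\end{definition}

To multiply terms, multiply their coefficients and take the disjoint union of their legs and classes. Weights then multiply. The exponent $s<1$ will let us truncate small terms.

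A \emph{state} consists of the set $U$ of remaining vertices, a partition of $V\setminus U$ into \emph{eliminated blocks}, a number $\zeta$, and a list of terms on $U$. It defines the function
\[
W(c)=e^{\zeta}\prod_{uv\in E(G[U])}(1-\delta_{uv}(c))\cdot\exp\Bigl(\sum_tt(c)\Bigr),\qquad c\in[q]^U .
\]
Initially $U=V$, $\zeta=0$, and the list is empty. Terms without legs are absorbed into $\zeta$.

Legs carry labels, which are assigned in Section~\ref{sec:step}. A leg is either a \emph{moved leg} or an \emph{edge leg}. An edge leg at $u$ is labeled by an edge of $G$ from $u$ to an eliminated block, and it is \emph{paid} or \emph{unpaid}. A leg is \emph{settled} if it is paid or moved. The legs of a term are also divided into \emph{groups}. Each moved leg is a group by itself, and every other group consists of edge legs from one block.

A term is \emph{primary} if its legs are all paid and form one group. We then call it a primary term \emph{of} the corresponding block. The other terms form the remainder.

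\subsection{Admissible blocks}

For an eliminated block $B$, let $N(B)$ be its set of neighbors in $U$, and let $e(u,B)$ count the edges between $u$ and $B$. Call $B$ \emph{wide} if $|N(B)|\ge3$. For distinct $u,v\in U$ put
\[
m(u,v)=\sum_{B:\,N(B)=\{u,v\}}\min\{e(u,B),e(v,B)\}.
\]
Clearly $\sum_vm(u,v)\le\Delta$. Let $H$ be the graph on $U$ whose edges are the pairs with $m(u,v)>0$. We write $m(C)$ for the sum of $m$ over pairs inside $C$, and $m(C,C')$ for the sum over pairs between disjoint sets $C$ and $C'$.

\begin{definition}[admissible block]
A nonempty set $K\subseteq U$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $|K|\le b$, and $H[K]$ is connected;
\item[(A2)] each $w\in K$ has at most $d$ neighbors in $G[U]$, has at most $d$ neighbors in $H$, and is adjacent to at most $d$ wide blocks;
\item[(A3)] each $w\in K$ satisfies $\sum_{t\text{ not primary}}\|t\|\,|t|\,|t|_{\{w\}}\le\kappa$;
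\item[(A4)] every $C\subseteq K$ satisfies $m(C)+m(C,U\setminus K)\le(1-\eps)|C|\,q\ln q$.
\end{enumerate}
\end{definition}

Condition (A4) says that no part of $K$ gains enough from its couplings to pay for copying a color from outside $K$.

\subsection{Eliminating a block}\label{sec:step}

Let $K$ be admissible and put $U'=U\setminus K$. Terms with no leg in $K$ are left alone. Among the others, let $\cJ$ consist of the primary terms of blocks that are not wide. Let $\cR$ consist of the rest, which we call \emph{atoms}. Each term in $\cJ$ involves at most two vertices, so
\[
\sum_{t\in\cJ}t=J_0+\sum_{uv}J_{uv}\delta_{uv},
\]
where $uv$ ranges over the edges of $H$ that meet $K$. An edge $wv$ of $H$ with $w\in K$ and $v\in U'$ is a \emph{link}. The factors of $W$ that involve $K$ have product $e^{J_0}\,I\,X\exp(\sum_{t\in\cR}t)$, where
\begin{align*}
I&=\prod_{uv\in E(G[K])}(1-\delta_{uv})\prod_{uv\in E(H[K])}e^{J_{uv}\delta_{uv}},\\
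X&=\prod_{wu\in E:\ w\in K,\ u\in U'}(1-\delta_{wu})\prod_{\text{links }wv}\bigl(1+(e^{J_{wv}}-1)\delta_{wv}\bigr).
\end{align*}

The function $I\ge0$ depends only on the partition of $K$ into color classes. Let $Z_K=\sum_{c_K}I>0$. For a partition $\rho$ of $K$ with $|\rho|$ parts, let $\E_\rho$ be the expectation when the parts receive independent uniform colors. Write $\rho'\preceq\rho$ if $\rho'$ refines $\rho$, and let $\mu$ be the M\"obius function of this order. M\"obius inversion gives, for every function $f$,
\begin{equation}\label{eq:nu}
\sum_{c_K}If=Z_K\sum_\rho\nu_\rho\E_\rho f,\qquad
\nu_\rho=\frac{q^{|\rho|}}{Z_K}\sum_{\rho'\preceq\rho}\mu(\rho',\rho)I(\rho').
\end{equation}
Taking $f=1$ shows that $\sum_\rho\nu_\rho=1$. Each partition $\rho$ is realized by $(1-O(1/q))q^{|\rho|}$ colorings, so $\sum_\rho q^{|\rho|}I(\rho)/Z_K=1+O(1/q)$. A summand of \eqref{eq:nu} with $\rho'\ne\rho$ loses at least one factor $q$ against the corresponding summand here. Hence
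\begin{equation}\label{eq:nusum}
\sum_\rho|\nu_\rho|\le1+O(1/q).
\end{equation}

\paragraph{Pieces.}
Define $h$ by $1+h=\sum_\rho\nu_\rho\E_\rho[X\exp(\sum_{t\in\cR}t)]$. Expanding $X$ and the exponential writes $h$ as a sum of \emph{pieces}
\begin{equation}\label{eq:piece}
\frac{\nu_\rho}{k!}\,\E_\rho\Bigl[\prod_{wu\in D}(-\delta_{wu})\prod_{wv\in S}(e^{J_{wv}}-1)\delta_{wv}\cdot t_1\cdots t_k\Bigr].
\end{equation}
Here $D$ is a set of edges of $G$ from $K$ to $U'$, $S$ is a set of links, and $t_1,\dots,t_k$ is a sequence of atoms. At least one of the three is nonempty. By (A1) and (A2), there are $O(1)$ choices of $(\rho,D,S)$.

We turn each piece into a term on $U'$. Give every member of $D$ and of $S$ its own class with two legs. The leg in $U'$ is an unpaid edge leg for a member of $D$, and a moved leg for a member of $S$. Call the legs in $K$ \emph{inner} and the others \emph{outer}. Merge classes that have legs in a common part of $\rho$, and repeat until no two do. Classes without inner legs stay as they are. A merged class that meets $j\ge1$ parts is treated in one of three ways.
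\begin{enumerate}
\item If it has no outer leg, delete it and multiply the coefficient by $q^{1-j}$.
\item If it contains a link, multiply by $q^{-j}$. Relocate all its inner legs to the outer end of one of its links, and label them moved.
\item Otherwise we call it a \emph{paying class}. Multiply by $q^{-j}$, delete its inner legs, and label all its unpaid legs paid.
\end{enumerate}
Different merged classes meet different parts, so the resulting term equals \eqref{eq:piece}. The edge legs created from $D$ form a new group. The other edge legs keep their groups, and different occurrences of an atom give different groups.

\paragraph{Outputs.}
The series $\ln(1+h)=\sum_{j\ge1}(-1)^{j+1}h^j/j$ is a sum of terms, one for each nonempty sequence of pieces. We call them \emph{outputs}. The new state is obtained by removing $\cJ$ and $\cR$ from the list, appending the outputs, and adding $J_0+\ln Z_K$ to $\zeta$. Lemma~\ref{lem:sum} will show that the series converges absolutely. Therefore the new function satisfies
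\begin{equation}\label{eq:exact}
W'(c')=\sum_{c_K}W(c',c_K).
\end{equation}

An output is a \emph{main term} of $K$ if it is a single piece with $k=0$ and $S=\emptyset$ in which all edges of $D$ meet the same part of $\rho$. Such a term is primary, has one class, and has coefficient $(-1)^{|D|}\nu_\rho/q$. A block has $O(1)$ main terms, each of weight $O(\theta)$.

We also allow \emph{rounding}: the coefficient of each output may be replaced by a number of no larger modulus at distance at most $2q^{-2}$. All estimates in Section~\ref{sec:blocks} hold with or without rounding.

\begin{lemma}\label{lem:legs}
Every group has at most $bd$ legs. In every class, the number of unpaid legs is at most the number of moved legs.
\end{lemma}
\begin{proof}
The first claim follows from $|D|\le bd$. For the second, a paying class has no unpaid legs left. In a class containing a link, no moved leg is lost, and each edge of $D$ supplies one unpaid leg and one moved leg.
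\end{proof}

\section{The Block Decomposition}\label{sec:blocks}

We now prove that admissible blocks never run out. Call a state \emph{tame} if, for each eliminated block, those of its primary terms that are not main terms have total weight at most $\theta\sqrt\kappa$. The initial state is tame.

\subsection{Estimates for one step}

In this subsection we eliminate an admissible block $K$ from a tame state.

\begin{lemma}\label{lem:J}
We have $|J_{uv}|\le(1+\eps/2)\,m(u,v)/q$ and $\sum_{t\in\cR}\|t\|\,|t|\,|t|_K=O(\kappa)$. The main terms in $\cR$ have total weight $O(\theta)$.
\end{lemma}
\begin{proof}
Let $B$ be a block with $N(B)=\{u,v\}$. Its main terms still in the list are those whose set $D$ has all its outer ends in $\{u,v\}$. Fix the partition $\rho$ of $B$ and one of its parts. The sum of $(-1)^{|D|}$ over the sets $D$ of edges from this part that reach both $u$ and $v$ is $1$ if the part is adjacent to both vertices, and $0$ otherwise. At most $\min\{e(u,B),e(v,B)\}$ parts are adjacent to both. By \eqref{eq:nusum}, the main terms of $B$ therefore contribute at most $(1+O(1/q))\min\{e(u,B),e(v,B)\}/q$ to $|J_{uv}|$, and rounding adds $O(q^{-2})$. The other primary terms of $B$ contribute at most $(\theta\sqrt\kappa)^{1/s}\le\sqrt\kappa/q$. Summing over $B$ proves the first claim.

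The primary atoms belong to at most $bd$ wide blocks. Each has at most $bd$ legs, and their total weight is $O(\theta)$. The other atoms are covered by (A3).
\end{proof}

\begin{lemma}\label{lem:piece}
The piece \eqref{eq:piece} has weight at most $\gamma\,\|t_1\|\cdots\|t_k\|$, where we may take:
\begin{enumerate}
\item[(a)] $\gamma=2/\lambda$, if $D=S=\emptyset$;
\item[(b)] $\gamma=O(\theta^j)$, if the piece has $j$ paying classes;
\item[(c)] $\gamma=O\bigl(\kappa^2\theta^j\min\{1,\theta\,m(w,v)\}\bigr)$, if in addition $S$ contains the link $wv$.
\end{enumerate}
In particular, $\gamma=O(\kappa^2)$ unless $D=S=\emptyset$.
\end{lemma}
\begin{proof}
If $D=S=\emptyset$, then $k\ge1$ and all inner legs are deleted. So at least one leg is lost, and (a) follows from \eqref{eq:nusum}. In general the piece has at most $\sum_i|t_i|+O(1)$ legs, and each paying class contributes a factor at most $1/q$. This proves (b) when $S=\emptyset$.

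Now let $S\ne\emptyset$. Suppose that the merged classes containing links meet $j_0\ge1$ parts of $\rho$, and let $C$ be the union of these parts. These classes contribute $q^{-j_0}$. Write $J(C)$ and $J(C,U')$ for the sums of $|J_{uv}|$ over pairs inside $C$ and over pairs between $C$ and $U'$.

Given $\rho'\preceq\rho$, split $C$ into singletons to obtain a partition $\rho''$. Then $|\rho''|\ge|\rho|-j_0+|C|$. Splitting preserves properness, so $I(\rho')\le e^{J(C)}I(\rho'')$. Also $Z_K\ge\frac12q^{|\rho''|}I(\rho'')$. Hence \eqref{eq:nu} gives
\[
|\nu_\rho|=O\bigl(q^{j_0-|C|}e^{J(C)}\bigr).
\]
Every link in $S$ has its inner end in $C$, and $|e^x-1|\le\min\{1,|x|\}e^{|x|}$. Therefore
\[
|\nu_\rho|\,q^{-j_0}\prod_{e\in S}|e^{J_e}-1|
=O\bigl(q^{-|C|}e^{J(C)+J(C,U')}\min\{1,|J_{wv}|\}\bigr).
\]
By (A4) and Lemma~\ref{lem:J}, $J(C)+J(C,U')\le(1-\eps/2)|C|\ln q$. So the right side is $O(q^{-\eps/2}\min\{1,m(w,v)/q\})$. Raise this to the power $s$, and use $q^{-\eps s/2}\le\kappa^2$ and $m(w,v)^s\le m(w,v)$. This proves (c) and the rest of (b).

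For the last claim, note that a piece with $D\ne\emptyset$ and $S=\emptyset$ has a paying class.
\end{proof}

\begin{lemma}\label{lem:sum}
The pieces have total weight $O(\kappa)$, and so do the outputs. For each atom $t$, the total weight of the outputs, each counted once for every occurrence of $t$ in it, is at most $\|t\|/4$.
\end{lemma}
\begin{proof}
The atoms have total weight $r=O(\kappa)$. By Lemma~\ref{lem:piece}, the pieces have total weight $r'=O(r+\kappa^2)=O(\kappa)$, so the outputs have total weight at most $\sum_{j\ge1}(r')^j=O(\kappa)$. The last quantity in the lemma is at most
\[
\|t\|\Bigl(\frac{2\beta}{\lambda}+O(\kappa^2)\Bigr)\sum_{k\ge1}kr^{k-1}\sum_{j\ge1}j(r')^{j-1}=\Bigl(\frac18+o(1)\Bigr)\|t\|.\qedhere
\]
\end{proof}

The same calculation gives a \emph{summation rule}, which we use repeatedly. Suppose that we sum the weights of outputs over all ways of marking at most two pieces and at most two atom occurrences in those pieces. The unmarked atoms and pieces contribute series bounded by $\sum_k(k+2)^2O(\kappa)^k=O(1)$. So the total is $O(1)$ times the weights of the marked atoms, times the bounds $\gamma$ for the marked pieces. If a further atom or piece is required to be present, we gain another factor $O(\kappa)$.

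\subsection{Counting legs}

Consider a sequence of steps from the initial state, each of which eliminates an admissible block from a tame state. The \emph{mass} of a kind of leg in a list of terms is the sum of $\|t\|$ times the number of legs of that kind in $t$.

\begin{lemma}\label{lem:first}
Let $v$ be a remaining vertex and let $e$ be an edge from $v$ to an eliminated block. For each kind of leg below, the mass in the current list plus the sum over all past steps of the mass in $\cR$ obeys the stated bound:
\begin{enumerate}
\item[(a)] unpaid legs labeled $e$: $O(\kappa^2)$;
\item[(b)] moved legs at $v$: $O(\kappa^2L)$;
\item[(c)] paid legs labeled $e$ in main terms: $O(\theta)$;
\item[(d)] paid legs labeled $e$ in other terms: $O(\theta\kappa)$.
\end{enumerate}
In particular, the current state is tame.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sum}, at most a quarter of the mass in $\cR$ is passed on to legs of the same kind in the outputs. So the quantity in question is at most $4/3$ times the total mass ever created in other ways. We bound this total by the summation rule.

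(a) These legs are created only when the other end of $e$ is eliminated, and only in a piece with a link. This gives $O(\kappa^2)$.

(b) A piece creates moved legs at $v$ only if it has a link to $v$, and it creates at most $O(1)+\sum_i|t_i|_K$ of them. So one step creates mass $O(\kappa^2\theta\,m(K,\{v\}))$. A block that contributes to $m(K,\{v\})$ has $v$ as its only neighbor after this step, and never contributes again. Hence
\begin{equation}\label{eq:links}
\sum_{\text{steps}}\theta\,m(K,\{v\})\le\theta\Delta\le L .
\end{equation}

(c) Main terms are created once, with total weight $O(\theta)$ per block.

(d) There are three sources. First, the leg may be paid in the step that creates it. Its piece then has a paying class. As the output is not a main term, there is also an atom, a link, a second paying class, or a second piece. This gives $O(\theta\kappa)$. Second, an unpaid leg may become paid later. This requires a paying class, so by (a) the total is $O(\theta\kappa^2)$. Third, a main term may be used as an atom. Its only class then has both an inner and an outer leg, so the piece has a link or a paying class. By (c) the total is $O(\kappa^2\theta)$.

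Each block has at most $bd$ edges to $U$. So (d) shows that its primary terms other than main terms have total weight $O(\theta\kappa)\le\theta\sqrt\kappa$.
\end{proof}

Summing (d) over the edges at $v$ gives only $O(\kappa L)$, which is too large for (A3). We gain the missing factor by counting pairs of legs.

\begin{lemma}\label{lem:second}
In the current state,
$\displaystyle\sum_{t\text{ not primary}}\|t\|\,|t|^2=O(\kappa^2L\ln q)\,|U|=o(\kappa)\,|U|$.
\end{lemma}
\begin{proof}
Keep the current set $U$ fixed, and put $\omega=\theta\ln q$. Consider pairs of legs of one term that both sit in $U$ and lie in different groups. Give such a pair the value $1$ if both legs are settled, and $\omega$ otherwise. For each earlier state, let $Q$ be the sum over all terms $t$ of $\|t\|$ times the total value of the pairs in $t$. Initially $Q=0$.

Consider a past step, with block $K$. Let $f$ be the mass in $\cR$ of the settled legs in $U$, and let $g$ be that of the unpaid legs in $U$. Both are $O(\kappa)$ by Lemma~\ref{lem:J}. Let $\chi=1$ if $K$ has a neighbor in $U$, and $\chi=0$ otherwise. The pairs in the outputs are of four types.

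\emph{Type 1: one leg is a moved leg created in this step.} Mark its piece, which has a link to some $v\in U$. That piece creates at most $O(1)+\sum_i|t_i|_K$ moved legs. The whole output has $O(1)$ legs per piece, plus $|t|$ legs per occurrence of an atom $t$. Multiply these two counts and apply the summation rule. The sums over marked atoms are $\sum\|t\||t|_K$, $\sum\|t\||t|$ and $\sum\|t\||t|_K|t|$, and Lemma~\ref{lem:J} bounds all three. So these pairs contribute $O(\kappa^2\theta\,m(K,U))$.

In the other types, each leg is either inherited in place from an atom or is a new edge leg.

\emph{Type 2: both legs are inherited from the same atom occurrence.} The pair was already counted in that atom. Its value can rise only if the piece has a paying class, and then by a factor at most $1/\omega$. So these pairs contribute at most $\frac14+O(\theta/\omega)\le1$ times the amount that the atoms contributed to $Q$.

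\emph{Type 3: the legs are inherited from different atom occurrences, and both were settled.} These pairs contribute $O(f^2)$.

\emph{Type 4: all other pairs.} One leg is a new edge leg or was unpaid. If it is unpaid in the output, the pair has value $\omega$. Otherwise its piece has a paying class and contributes a factor $O(\theta)=O(\omega)$. So the pairs with at least one inherited leg contribute $O(\omega(g+\chi)(f+g))=O(\omega(f+g))$. Two new edge legs in different groups belong to different pieces, and the other piece contributes $O(\kappa^2)$. Such pairs contribute $O(\omega\kappa^2\chi)$.

Thus the step increases $Q$ by at most
\begin{equation}\label{eq:increase}
O\bigl(\kappa^2\theta\,m(K,U)+f^2+\omega(f+g)+\omega\kappa^2\chi\bigr).
\end{equation}
Write $f=f'+f''$, where $f'$ comes from main terms. Then $f'=O(\theta)$ and $f''=O(\kappa)$. By Lemma~\ref{lem:first}, the sums over all past steps satisfy
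\[
\sum f'=O(L|U|),\qquad \sum f''=O(\kappa L|U|),\qquad \sum g=O(\kappa^2\Delta|U|),\qquad \sum\chi\le\Delta|U| .
\]
In particular $\sum f^2=O(\kappa^2L|U|)$. Also $\omega\le\kappa^2$ and $\omega\Delta\le L\ln q$. Summing \eqref{eq:increase} and using \eqref{eq:links}, we find that $Q=O(\kappa^2L\ln q)|U|$ in the current state.

Finally, let $t$ be a term that is not primary, with $j$ settled legs. By Lemma~\ref{lem:legs}, $|t|\le2j$. If the settled legs meet at least two groups, they form $\Omega(j^2)$ pairs of value $1$, because groups have bounded size. Such terms contribute $O(Q)$ to the sum. Otherwise the settled legs lie in one group. If they were all paid, Lemma~\ref{lem:legs} would rule out unpaid legs, and $t$ would be primary. So $t$ has a single settled leg, which is moved, and $|t|\le2$. Such terms contribute $O(\kappa^2L|U|)$ by Lemma~\ref{lem:first}(b). The last equality in the lemma follows from \eqref{eq:scales}.
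\end{proof}

\subsection{Existence of admissible blocks}

An eliminated block need not be connected in $G$. It can nevertheless be contracted to a single vertex.

\begin{lemma}\label{lem:planar}
The graph $H$ is planar. There are at most $6|U|$ pairs $(u,B)$ with $B$ wide and $u\in N(B)$.
\end{lemma}
\begin{proof}
For the blocks $B$ with $N(B)\ne\emptyset$, we maintain pairwise disjoint connected sets $T(B)$ with $B\subseteq T(B)\subseteq V\setminus U$. When $K$ is eliminated, let $T(K)$ be the union of $K$ and all sets $T(B)$ with $\emptyset\ne N(B)\subseteq K$. This set is connected by (A1), since each edge of $H[K]$ comes from one of these blocks. The blocks that were absorbed have no remaining neighbors, so disjointness is preserved.

Contracting the sets $T(B)$ shows that the bipartite incidence graph between $U$ and the blocks is a minor of $G$. The graph $H$ is a minor of this incidence graph, so it is planar. If there are $j$ wide blocks with $i$ incidences in total, then $3j\le i\le2(|U|+j)$. Hence $j\le2|U|$ and $i\le6|U|$.
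\end{proof}

\begin{theorem}\label{thm:exists}
Every state reached from the initial state by eliminating admissible blocks is tame. If $U\ne\emptyset$, it has an admissible block. This block can be chosen to satisfy (A3) with $\kappa/2$ in place of $\kappa$.
\end{theorem}
\begin{proof}
Tameness follows by induction from Lemma~\ref{lem:first}. By Lemma~\ref{lem:planar}, at most $18|U|/d<\eps|U|/3$ vertices violate (A2). By Lemma~\ref{lem:second}, fewer than $\eps|U|/3$ vertices violate (A3) with $\kappa/2$. Let $Y_0$ consist of these vertices and a separator of $H$ from Theorem~\ref{thm:LT} with $\alpha=\eps/3$. Then $|Y_0|<\eps|U|$.

Start with $Y=Y_0$. As long as some $C\subseteq U\setminus Y$ satisfies
\[
m(C)+m(C,Y)>(1-\eps)|C|\,q\ln q,
\]
add $C$ to $Y$. When this stops,
\[
(1-\eps)(|Y|-|Y_0|)\,q\ln q\le m(Y)\le\frac{\Delta|Y|}2\le(1-2\eps)|Y|\,q\ln q .
\]
Hence $|Y|\le|Y_0|/\eps<|U|$. Let $K$ be any component of $H-Y$. It satisfies (A1), (A2) and the stronger form of (A3). For $C\subseteq K$ we have $m(C,U\setminus K)=m(C,Y)$, so it also satisfies (A4).
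\end{proof}

The inequality $m(Y)\le\Delta|Y|/2$ is the source of the constant $2$ in the threshold.

\section{Counting Algorithms}

\subsection{FPTAS on planar graphs}\label{sec:fptas}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $\sigma$ be the largest power of two such that $\sigma\le q^{-2}$ and $(2\sigma)^{1-s}\le\xi/(8n)$. Starting from the initial state, repeat the following while $U\ne\emptyset$.
\begin{enumerate}
\item Find an admissible block by trying all sets of at most $b$ vertices.
\item Eliminate it. Round the coefficient of each output to a multiple of $\sigma$ that has no larger modulus and lies within $2\sigma$. Discard the outputs whose coefficient becomes zero.
\end{enumerate}
Return $e^\zeta$. Theorem~\ref{thm:exists} guarantees that the first step succeeds, even if (A3) and (A4) are tested numerically: the former has room to spare, and the latter compares integers with fixed thresholds.

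\emph{Accuracy.} Rounding changes a coefficient $a$ by at most $\min\{|a|,2\sigma\}\le|a|^s(2\sigma)^{1-s}$. The outputs of a step have total weight at most $1$. So \eqref{eq:exact} holds at every $c'$ up to a factor $e^{\pm\xi/(8n)}$. We compute each increment of $\zeta$ to additive error $\xi/(8n)$ as well. Initially $\sum_cW(c)=P(G,q)$, and finally $W=e^\zeta$. There are at most $n$ steps, so the answer is within $e^{\pm\xi/4}$.

\emph{Running time.} A retained output has $|a_t|\ge\sigma$. Hence each step retains at most $\sigma^{-s}$ outputs, and each has $O(\log(1/\sigma))$ legs. These outputs can be listed efficiently. The atoms have total weight at most $1/2$, so there are $O(\tau^{-s})$ sequences of atoms whose coefficients have product at least $\tau$ in modulus. This family is closed under taking prefixes, and we generate it by extending prefixes one atom at a time. By the proof of Lemma~\ref{lem:piece}, the coefficient of a piece is at most a constant times this product. So we can list all pieces with coefficient at least $\sigma/2$ in modulus. The pieces also have total weight at most $1/2$, and the same search lists the relevant sequences of pieces. Polynomially many bits suffice for all arithmetic. The total time is polynomial in $n^b$ and $1/\sigma$, which is $(nq/\xi)^{O_\eps(1)}$.

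\emph{Sampling.} Color the blocks in the reverse order of elimination. Given the colors $c'$ of $U'$, choose $c_K$ among the at most $q^b$ possibilities with probability proportional to $W(c',c_K)$. By the approximate form of \eqref{eq:exact}, the product of these probabilities telescopes. Every proper coloring is produced with probability $e^{\pm\xi/2}/P(G,q)$.
\end{proof}

\subsection{Minor-closed classes and complex roots}

When $\Delta\le(1-\eps)|q|\ln|q|$, blocks consisting of one vertex suffice. We can then treat all primary terms exactly, including those of wide blocks, and planarity is no longer needed.

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
We may assume that $\eps<1/4$. Use $|q|$ in place of $q$ in all parameters and estimates, take $b=\beta=1$, and let constants depend on $\cG$ too. We describe the changes to Sections~\ref{sec:structure} and~\ref{sec:blocks}.

\emph{Averaging.} All functions in the process depend only on the partition $\pi$ of $U$ into color classes. For a function $f$ of this partition and a partition $\pi$ of $U\setminus\{w\}$, define
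\[
(\E_wf)(\pi)=\frac1q\Bigl[\sum_{A\in\pi}f(\pi\text{ with $w$ added to }A)+(q-|\pi|)\,f(\pi\cup\{\{w\}\})\Bigr].
\]
For a positive integer $q$ this averages over the color of $w$. For complex $q$ it is still linear, and it acts on terms by the rules of Section~\ref{sec:step}. Applying $q\E_w$ for all $w\in V$ to $\prod_{uv\in E}(1-\delta_{uv})$ gives $P(G,q)$, because both sides are polynomials in $q$ that agree at large integers. For a block $K=\{w\}$ we have $Z_K=q$ and a single coefficient $\nu_\rho=1$.

\emph{Admissibility.} Let $m(u,v)$ now be the number of eliminated common neighbors of $u$ and $v$, and define $H$ from it as before. Put $d=8c_\cG$ and $d'=8c_\cG d^2$. Call $w$ admissible if it has at most $d$ neighbors in $G[U]$, has at most $d'$ neighbors in $H$, and satisfies (A3).

Each eliminated vertex has at most $d$ neighbors in $U$, so it accounts for at most $d^2$ edges of $H$. Choosing one of these edges for each eliminated vertex gives a minor of $G$. Thus $H$ is a union of $d^2$ minors of $G$, and it has at most $c_\cG d^2|U|$ edges by Theorem~\ref{thm:Mader}. Each of the two degree conditions therefore fails for at most a quarter of $U$.

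\emph{Links.} Let $\cJ$ consist of all primary terms with a leg at $w$. The legs of a group are created in one class, and classes are never split. Hence
\[
\sum_{t\in\cJ}t=J_0+\sum_{\emptyset\ne A\subseteq N_H(w)}J_A\,\delta_{A\cup\{w\}} .
\]
Put $F(A)=\sum_{\emptyset\ne A'\subseteq A}J_{A'}$. An eliminated neighbor $x$ of $w$ contributes to $F(A)$ only if it has a neighbor in $A$. In that case its main terms contribute $1/q$, up to rounding, and by tameness its other primary terms contribute $o(1/|q|)$. Moreover, $x$ contributes to $F(A)-F(A\setminus\{v\})$ only if it is adjacent to $v$. Therefore
\[
|F(A)|\le(1-\eps/2)\ln|q|,\qquad |F(A)-F(A\setminus\{v\})|=O(m(w,v)/|q|).
\]
If $A^*$ is the set of vertices in $N_H(w)$ that have the color of $w$, then $\sum_{t\in\cJ}t-J_0=F(A^*)$. By inclusion--exclusion,
\[
\exp\Bigl(\sum_{t\in\cJ}t-J_0\Bigr)=1+\sum_{A\ne\emptyset}X_A\,\delta_{A\cup\{w\}},\qquad
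X_A=\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}e^{F(A')}.
\]
For $v\in A$, pair each $A'\ni v$ with $A'\setminus\{v\}$. This gives
\[
|X_A|=O\bigl(|q|^{1-\eps/2}\min\{1,m(w,v)/|q|\}\bigr).
\]
We use these $O(1)$ summands as the links, and a piece contains at most one of them. A link has one class, with an inner leg at $w$ and a moved leg at each vertex of $A$. The average $\E_w$ supplies a factor $1/q$. So Lemma~\ref{lem:piece} holds, with part (c) valid for every $v\in A$.

\emph{Conclusion.} There are now no primary atoms, so the bound on atoms in Lemma~\ref{lem:J} is just (A3). An eliminated neighbor of $v$ contributes to $m(w,v)$ in at most $d$ steps, so \eqref{eq:links} holds with $dL$ in place of $L$. Lemmas~\ref{lem:legs}, \ref{lem:sum}, \ref{lem:first} and~\ref{lem:second} now follow by the same proofs. Thus (A3) fails for only $o(|U|)$ vertices, and an admissible vertex always exists.

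Run the process without rounding. The lists are then countable with finite total weight, and every step is exact. At the end $P(G,q)=e^\zeta\ne0$. For positive integers $q$, rounding as in Section~\ref{sec:fptas} gives the algorithm.
\end{proof}

\section{Hardness}

Fix $q\ge4$, and let $\ell$ be as in Theorem~\ref{thm:hard}. We reduce from the problem with unbounded degree.

\begin{theorem}[Guo and Zhang~{\cite[Theorem 2]{GZ}}]\label{thm:GZ}
For every $q\ge4$, an FPRAS for $P(G,q)$ on all planar graphs would imply $\mathrm{NP}=\mathrm{RP}$.
\end{theorem}

\subsection{An ordered patch}

Given integers $r$ and $D$, put $M=10D(r+1)$. A \emph{patch} is the grid $\{0,\dots,M\}^2$ with every edge replaced by $\ell$ internally disjoint paths of length two. Its \emph{ports} are the vertices $z_i=(10Di,0)$ for $1\le i\le r$. The patch is planar and has maximum degree $4\ell$. The ports lie on its outer face and have degree $3\ell$.

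The \emph{ideal law} with parameter $\alpha$ colors the ports as follows. Choose a uniform \emph{phase} $y\in[q]$. Independently for each port, use $y$ with probability $\alpha$, and otherwise use a fresh uniform color.

\begin{lemma}\label{lem:patch}
There are $\alpha_0,c_1>0$, depending only on $q$, with the following property. For all large $D$ and all $r$, the port colors in a uniform proper coloring of the patch are within total variation distance $O(M^4e^{-c_1D})$ of the ideal law with some parameter $\alpha\ge\alpha_0$.
\end{lemma}
\begin{proof}
Sum over the colors of the middle vertices. A grid edge then has weight $(q-1)^\ell$ if its ends agree, and $(q-2)^\ell$ otherwise. This is a ferromagnetic Potts model. We can sample it from the free random-cluster measure with
\[
p=1-\Bigl(\frac{q-2}{q-1}\Bigr)^\ell>\frac{\sqrt q}{1+\sqrt q}
\]
by giving the clusters independent uniform colors. Theorem~\ref{thm:decay} applies.

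Distances below are in the maximum norm. Let $A_i$ be the event that the cluster of $z_i$ reaches distance $D$ from $z_i$. Let $\Lambda_i=z_i+[-3D,3D]\times[0,6D]$. These boxes are disjoint. Let $\alpha$ be the probability of $A_i$ under the free measure on $\Lambda_i$, which does not depend on $i$.

Condition on all edges outside $\Lambda_i$. The resulting boundary condition wires vertices only on the left, top and right sides of $\Lambda_i$. Couple the conditional measure monotonically with the free measure on $\Lambda_i$, exploring inward from these three sides. Suppose that the free configuration has an open path separating the three sides from the half-box of radius $D$ around $z_i$. Inside the outermost such path the two measures have the same boundary condition, so we can make them agree there. If there is no such path, there is an open dual path of diameter at least $D$. This has probability $O(D^4e^{-c_0D})$. Hence the indicators of $A_1,\dots,A_r$ are within total variation distance $O(rD^4e^{-c_0D})$ of independent Bernoulli variables with mean $\alpha$.

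To bound $\alpha$ from below, fix a large constant $R$. Suppose that the half-box of radius $R$ around $z_i$ is not connected to distance $D$. Then an open dual path joins two points below the bottom side, one on each side of this half-box. By Theorem~\ref{thm:decay}, this has probability at most $\sum_{x,x'\ge R}C_0e^{-c_0(x+x')}\le1/2$. With probability bounded below, all edges of the small half-box are open. The FKG inequality now gives $\alpha\ge\alpha_0$.

Two distinct clusters of diameter at least $D$ are separated by an open dual path or cycle of diameter at least $D/2$. So, except with probability $O(M^4e^{-c_0D/2})$, all ports for which $A_i$ holds lie in one cluster. Take its color as the phase, or an independent color if there is no such port. Every other port lies in a cluster that contains no further port, and so receives an independent uniform color.
\end{proof}

\subsection{The reduction}

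\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $G$ be a planar graph with $n\ge2$ vertices, and let $0<\xi<1$. Replace each vertex by a copy of one patch with $r=kn$ ports. Replace each edge by $k$ edges joining ports of the two corresponding patches. Use each port at most once, following the cyclic order in a plane drawing of $G$. The resulting graph $G'$ is planar and triangle-free, and has maximum degree $4\ell$.

Let $Z_0$ be the number of proper colorings of a patch. Then $P(G',q)/Z_0^n$ is the probability that no new edge is monochromatic when the patches are colored independently and uniformly.

Under the ideal law, the new edges behave independently once the phases are given. Such an edge is properly colored with probability $a=1-(1-\alpha^2)/q\ge3/4$ if its two phases differ, and with probability $a-\alpha^2$ if they agree. So under the ideal law the probability above equals
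\[
q^{-n}a^{k|E|}\sum_{y\in[q]^V}\Bigl(1-\frac{\alpha^2}{a}\Bigr)^{k\,|\{uv\in E:\,y_u=y_v\}|}.
\]
The sum differs from $P(G,q)$ by at most $q^n(1-\alpha_0^2)^k$, and $P(G,q)\ge1$ by the four color theorem. Choose $k=O(n+\log(1/\xi))$ so that this error is at most $\xi/4$. Then choose $D=O(kn)$ so that $n$ times the error in Lemma~\ref{lem:patch} is at most $\frac\xi4q^{-n}(3/4)^{3kn}$. The graph $G'$ has polynomial size, and
\[
P(G',q)=(1\pm\xi)\,(Z_0/q)^n\,a^{k|E|}\,P(G,q).
\]

An FPRAS for maximum degree $4\ell$ estimates $Z_0$ when applied to one patch. The displayed formula also holds with a single edge in place of $G$, using the same patch and the same $k$. So two patches joined by $k$ edges give an estimate of $a^k$. Running the construction and the three estimates with accuracy $\xi/(Cn)$, for a large constant $C$, yields an FPRAS for $P(G,q)$. Theorem~\ref{thm:GZ} then gives $\mathrm{NP}=\mathrm{RP}$.

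Finally, $\ln\frac{q-1}{q-2}\ge\frac1q$ and $\ln(1+\sqrt q)\le\frac12\ln q+q^{-1/2}$. Hence $4\ell\le2q\ln q+4\sqrt q+4$.
\end{proof}

For example, approximately counting $4$-colorings is NP-hard on triangle-free planar graphs of maximum degree $12$.

\subsection{The threshold}

\begin{corollary}
Let $\eps>0$, and let $\Delta$ be sufficiently large. On planar graphs of maximum degree at most $\Delta$, counting $q$-colorings
\begin{itemize}
\item has an FPTAS if $q\ge(1+\eps)\Delta/(2\ln\Delta)$;
\item has no FPRAS, unless $\mathrm{NP}=\mathrm{RP}$, if $3\le q\le(1-\eps)\Delta/(2\ln\Delta)$.
\end{itemize}
Moreover, as $\Delta\to\infty$, the largest modulus of a chromatic root of such a graph is $(1+o(1))\Delta/\ln\Delta$.
\end{corollary}
\begin{proof}
In the first case $2q\ln q\ge(1+\eps/2)\Delta$, so Theorem~\ref{thm:alg} applies. In the second case $2q\ln q+4\sqrt q+4\le\Delta$, so Theorem~\ref{thm:hard} applies for $q\ge4$. For $q=3$, it is already NP-complete to decide whether a planar graph of maximum degree four has a proper coloring~\cite{GJS}. The upper bound on the roots follows from Theorem~\ref{thm:minor}, and $K_{2,\Delta}$ gives the lower bound~\cite{BHSW}.
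\end{proof}

\end{document}
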